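# Uniform bounds for strongly competing systems driven by polyharmonic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the system
$$(-\Delta)^m u_i+\beta\,u_i\sum_{j\ne i}c_{ij}u_j^2=f_i,\qquad i=1,\dots,N,$$
where $m\ge2$, the $f_i$ are bounded, and $\beta>0$ is arbitrarily large. We look for interior estimates independent of $\beta$, with no assumption of sign, symmetry or minimality on the solutions.

In the plane we obtain a uniform $C^{m-1,1}$ bound for every $m$, and we show that it is optimal. For the bilaplacian we obtain a uniform $C^{1,\alpha}$ bound in every dimension, with an explicit range of $\alpha$. For $m\ge3$ we obtain uniform Hölder bounds up to dimension $2m+1$. Liouville theorems for entire solutions follow.

The proofs use Weiss-type monotonicity formulas for $(-\Delta)^m$, a three-ball inequality, and a product estimate for two competing components.

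## 1. Introduction

### 1.1. Mathematical setting and motivations

Let $m,n,N\ge2$, and let $c_{ij}=c_{ji}>0$. We consider maps $u=(u_1,\dots,u_N)$, defined in an open subset of $\mathbb R^n$, that solve
$$(-\Delta)^m u+\beta\,\nabla G(u)=f,\qquad G(u):=\frac12\sum_{i<j}c_{ij}u_i^2u_j^2,\tag{1.1}$$
with $\beta>0$ and $f\in L^\infty$. A *solution* is a locally bounded distributional solution. It belongs to $W^{2m,p}_{\rm loc}$ for all $p<\infty$, with norms that depend on $\beta$. Since $f$ is arbitrary, (1.1) covers bounded families of solutions of
$$(-\Delta)^mu_i+\mu_iu_i=\omega_iu_i^3-\beta u_i\sum_{j\neq i}c_{ij}u_j^2 .$$

For $m=1$ this is the Gross–Pitaevskii system for a mixture of condensates. For $m=2$ it is the natural penalization of the problem of dividing a region among clamped plates. As $\beta\to\infty$ the components acquire disjoint supports and a free boundary appears. The basic question is how much regularity is retained uniformly in $\beta$.

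### 1.2. Comparison with earlier work

For $m=1$ the answer is known. Caffarelli and Lin [CL] proved uniform Hölder bounds for minimizers, and Wei and Weth [WW] proved equicontinuity in the plane. Noris, Tavares, Terracini and Verzini [NTTV] obtained Hölder bounds for positive solutions; see also [STTZ]. Soave and Zilio [SZ] reached the optimal Lipschitz bound. This theory relies on the maximum principle and on the monotonicity formulas of Almgren and of Alt–Caffarelli–Friedman [ACF].

For $m\ge2$, phase separation of least energy solutions of critical systems was proved by Clapp, Fernández and Saldaña [CFS] and by Fernández, Palmas and Torres Orozco [FPT]. Both papers impose symmetries that make the problem one-dimensional. The authors of [CFS] observe that extending the second order machinery appears to be out of reach. We know of no earlier uniform Hölder estimate for general solutions of (1.1), beyond what Sobolev embedding gives.

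More is known for higher order Bernoulli problems. Dipierro, Karakhanyan and Valdinoci [DKV] found a monotonicity formula of Weiss type [W] for the planar bilaplacian with homogeneity two. Lamboley and Nahon [LN] studied planar free boundaries. De Philippis, Hirsch and Nahon [DHN] proved optimal regularity of minimizers in every order by comparison with polyharmonic replacements. That comparison is not available for (1.1): our solutions need not minimize, and the replacement can raise the energy by an amount of order $\beta$.

### 1.3. Main results

#### 1.3.1. Uniform estimates

**Theorem 1.1.** *Let $n=2$ and $m\ge2$. Every solution of (1.1) in $B_1$ satisfies*
$$\|u\|_{C^{m-1,1}(B_{1/2})}\le C\big(\|u\|_{L^2(B_1)}+\|f\|_{L^\infty(B_1)}\big),$$
*where $C$ depends only on $m$, $N$ and $(c_{ij})$.*

This is optimal: by Proposition A.1, $D^mu$ has no modulus of continuity independent of $\beta$.

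In general dimension we set
$$\gamma:=\begin{cases}2-\frac n2+\sqrt{1+\frac{(n-2)^2}4}&\text{if } m=2,\\[2pt] m+1-\frac n2&\text{if } m\ge3.\end{cases}$$
Thus $\gamma=m$ in the plane. For $m=2$ we have $\gamma>1$ in every dimension, and $\gamma=\frac{1+\sqrt5}2$ when $n=3$. We always assume $\gamma>0$, that is, $m=2$ or $n\le 2m+1$. For noninteger $\lambda$ we write $C^\lambda=C^{\lfloor\lambda\rfloor,\lambda-\lfloor\lambda\rfloor}$.

**Theorem 1.2.** *Let $\lambda\in(0,\gamma)$ be noninteger. Every solution of (1.1) in $B_1\subset\mathbb R^n$ satisfies*
$$\|u\|_{C^{\lambda}(B_{1/2})}\le C\big(\|u\|_{L^2(B_1)}+\|f\|_{L^\infty(B_1)}\big),$$
*where $C$ depends only on $m$, $n$, $N$, $(c_{ij})$ and $\lambda$.*

For $n\ge3$ we do not claim that $\gamma$ is optimal. Whether Theorem 1.1 holds in those dimensions remains open.

#### 1.3.2. Entire solutions, and segregated limits

**Corollary 1.3.** *Let $u$ solve (1.1) in $\mathbb R^n$ with $f=0$. Suppose that, at infinity, $|u(x)|=O(|x|^\lambda)$ for some $\lambda<\gamma$, or that $n=2$ and $|u(x)|=o(|x|^m)$. Then $u$ is a polynomial with at most one nonzero component.*

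**Corollary 1.4.** *Let $u^k$ solve (1.1) in $\Omega$ with $\beta_k\to\infty$ and $f^k\to f$ weakly\* in $L^\infty$, and let $u^k$ be bounded in $L^2(\Omega)$. Then a subsequence converges in $C^\lambda_{\rm loc}$, for all noninteger $\lambda\in(0,\gamma)$, to a map $U$ such that $U_iU_j=0$ for $i\neq j$ and $(-\Delta)^mU_i=f_i$ in $\{U_i\ne0\}$. If $n=2$, then $U\in C^{m-1,1}_{\rm loc}$.*

#### 1.3.3. Monotonicity formulas

**Theorem 1.5.** *Let $u$ solve (1.1) in $B_R(x)$ with $f=0$. Let $\lambda\ge0$ satisfy $m-\frac n2<\lambda\le\gamma$, and put $v(t,\omega):=e^{-\lambda t}u(x+e^t\omega)$. There is a quadratic differential expression $\mathcal B$, depending only on $m,n,\lambda$, such that*
$$W(t):=\int_{\mathbb S^{n-1}}\Big(\mathcal B(v)+\beta e^{(2m+2\lambda)t}G(v)\Big)$$
*is nondecreasing for $t<\log R$. If $\lambda<\gamma$, then $W'\ge c\int_{\mathbb S^{n-1}}|v_t|^2$.*

For $m=n=\lambda=2$, the quadratic part corresponds to the formula of [DKV], where the exceptional term $r^2\log r$ also appears. For the bilaplacian, formulas with $\lambda=0$ and $\lambda<0$ are due to [CWY] and [DDWW]. Related weighted identities on the cylinder were used in [MM1, MM2].

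### 1.4. Organization of the paper

Section 2 collects energy estimates. Section 3 proves Theorem 1.5 and a three-ball inequality. Section 4 shows that segregated limits of slow growth have only one component, and Section 5 deduces Theorem 1.2. Sections 6 and 7 treat the endpoint $\lambda=m$ in the plane and prove Theorem 1.1. The corollaries are proved in Section 8, and optimality in Appendix A.

## 2. Energy estimates and segregated limits

Constants never depend on $\beta$, and $\|f\|$ denotes the sup norm. We set
$$h_i(x,r):=\Big(\frac1{|B_r|}\int_{B_r(x)}u_i^2\Big)^{1/2},\quad h:=\Big(\sum_ih_i^2\Big)^{1/2},\quad \hat h:=\min_i\Big(\sum_{j\ne i}h_j^2\Big)^{1/2},\quad a_\lambda:=r^{-\lambda}h .$$
Thus $\hat h$ measures all components except the largest. The map $u(x+r\,\cdot)/A$ solves (1.1) with coupling $\beta r^{2m}A^2$ and right-hand side $r^{2m}f(x+r\,\cdot)/A$. We use rescaled forms of our estimates without comment.

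**Lemma 2.1.** *If $u$ is a solution in $B_2$, then for each $i$*
$$\|u_i\|^2_{H^m(B_1)}+\beta\sum_{j\ne i}\int_{B_1}u_i^2u_j^2\le C\big(h_i(0,2)+\|f\|\big)^2 .$$

*Proof.* Test the $i$th equation with $\eta^{2m}u_i$, where $\eta$ is a cutoff. The coupling term is nonnegative. Intermediate derivatives are absorbed by the standard inequality $\|\eta^jD^ju_i\|_{L^2}\le\varepsilon\|\eta^mD^mu_i\|_{L^2}+C_\varepsilon\|u_i\|_{L^2(B_2)}$ for $j<m$. ∎

**Definition 2.2.** The class $\mathcal S$ consists of the $L^2_{\rm loc}(\mathbb R^n)$ limits of solutions $u^k$ in $B_{R_k}$ with $R_k\to\infty$, $\beta_k\to\infty$ and $\|f^k\|\to0$.

This class is closed under translations, dilations, multiplication by positive constants and $L^2_{\rm loc}$ limits. By Lemma 2.1, each $U\in\mathcal S$ satisfies
$$U_iU_j=0\quad(i\neq j),\qquad \|U_i\|_{H^m(B_1)}\le Ch_i(0,2).\tag{2.1}$$
Testing with $\eta u_i^k$ and using weak lower semicontinuity, we also get
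$$\int D^mU_i\cdot D^m(\eta U_i)\le0\qquad\text{for } 0\le\eta\in C_c^\infty(\mathbb R^n).\tag{2.2}$$

The next lemma says that a component which fills a ball forces the others to decay quickly.

**Lemma 2.3.** *Let $u^k$ be solutions in $B_2$ with $\beta_k\to\infty$, or elements of $\mathcal S$ (in which case $f^k:=0$). Suppose that $u_1^k\to U_1$ in $L^2(B_1)$ and that $U_1\ne0$ a.e. Then, for $j\ne1$,*
$$h_j^k(0,1)\le o(1)\big(h^k_j(0,2)+\|f^k\|\big).$$

*Proof.* The functions $w^k:=u^k_j/(h_j^k(0,2)+\|f^k\|)$ are bounded in $H^m(B_1)$, and $\int_{B_1}(u_1^kw^k)^2\to0$. By Fatou's lemma, every $L^2$ limit point $w$ satisfies $U_1w=0$. Hence $w=0$. ∎

## 3. The monotonicity formula, and proof of Theorem 1.5

We call $\lambda$ *admissible* if $\lambda\ge0$ and $m-\frac n2<\lambda<\gamma$. The case $n=2$, $\lambda=m$ is called *critical*.

Fix a center $x$ and let $v$ be as in Theorem 1.5. Put
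$$\nu:=\lambda-m+\tfrac n2,\qquad\sigma:=2m+2\lambda,\qquad b(t):=\beta e^{\sigma t},\qquad g:=e^{(2m-\lambda)t}f(x+e^t\omega).$$
Then (1.1) becomes
$$\mathcal Pv+b\,\nabla G(v)=g.\tag{3.1}$$
On spherical harmonics of degree $q$, the elliptic operator $\mathcal P$ acts as $P_q(\nu+\partial_t)$, where
$$P_q(\zeta):=\prod_{j=0}^{m-1}\big(\mu^2-(\zeta+m-1-2j)^2\big),\qquad\mu:=q+\tfrac{n-2}2 .$$
This follows by iterating $-\Delta(r^zY_q)=\big(\mu^2-(z+\frac{n-2}2)^2\big)r^{z-2}Y_q$. The polynomial $P_q$ is even. We write
$$P_q(\nu+z)=\sum_{l=0}^me_l(q)(-z^2)^l-z\sum_{l=0}^{m-1}d_l(q)(-z^2)^l .$$
Here $e_l$ and $d_l$ are polynomials in $\mu^2$. We regard them as self-adjoint differential operators on the sphere, of orders $2(m-l)$ and $2(m-1-l)$.

**Lemma 3.1.** *If $\lambda$ is admissible, then $d_l(q)\ge c(1+q)^{2(m-1-l)}$ for all $l$ and $q$. In the critical case the same holds, except that $d_0(q)=0$ when $q\le m-2$ and $q\equiv m \pmod 2$.*

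*Proof.* We have $d_l=(-1)^{l+1}P_q^{(2l+1)}(\nu)/(2l+1)!$. As $q\to\infty$, this is asymptotic to $(2l+2)\binom m{l+1}\nu\, q^{2(m-1-l)}$. So it suffices to check signs for each fixed $q$.

If $m=2$, then $d_1=4\nu$ and $d_0=4\nu(\mu^2+1-\nu^2)$. The claim follows from the definition of $\gamma$.

For general $m$, regrouping the linear factors gives
$$P_q(1+z)=\big(\mu^2-(z+m)^2\big)\prod_{j=1}^{m-1}\big((\mu+m-2j)^2-z^2\big).\tag{3.2}$$
Hence, at $\nu=1$,
$$\sum_ld_l\,\xi^{2l}=2m\prod_{j=1}^{m-1}\big((\mu+m-2j)^2+\xi^2\big).$$
In particular every $d_l$ is nonnegative at $\nu=1$. At most one of the numbers $\mu+m-2j$ vanishes, and this settles the critical case.

As functions of $\nu$, the coefficients satisfy
$$d_l|_{\nu=0}=0,\qquad d_{m-1}=2m\nu,\qquad\partial_\nu^2d_l=-(2l+2)(2l+3)\,d_{l+1}.$$
By downward induction, each $d_l$ with $l<m-1$ is strictly concave on $[0,1]$, and therefore positive on $(0,1)$. This covers all admissible exponents when $m\ge3$. ∎

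Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\mathbb S^{n-1})$, and set
$$Q[\phi]:=\langle e_0\phi,\phi\rangle,\quad H^0[\phi]:=\tfrac12\langle d_0\phi,\phi\rangle,\quad\mathcal D:=\sum_{l=0}^{m-1}\langle d_l\partial_t^{l+1}v,\partial_t^{l+1}v\rangle,\quad\Gamma:=b\int_{\mathbb S^{n-1}}G(v).$$
The Leibniz rule in $t$ gives
$$\langle\mathcal Pv,v_t\rangle=\big(\tfrac12Q[v]+B_1[v]\big)'-\mathcal D,\qquad\langle\mathcal Pv_i,v_i\rangle=Q[v_i]+B_3[v_i]-\big(H^0[v_i]+B_2[v_i]\big)' .$$
Each $B_\ast[v]$ is a sum of terms $\langle\Lambda\partial_t^{j}v,\partial_t^{j'}v\rangle$, where $\Lambda$ is a multiple of some $e_l$ or $d_l$ and the total order is at most $2m$. In $B_1$ and $B_3$ both $j$ and $j'$ are positive. In $B_2$ at least one of them is positive.

Define
$$W:=\tfrac12Q[v]+B_1[v]+\Gamma,\qquad H_i:=H^0[v_i]+B_2[v_i],\qquad H:=\sum_iH_i.$$
By (3.1),
$$W'=\mathcal D+\sigma\Gamma+\langle g,v_t\rangle,\qquad H_i'=Q[v_i]+B_3[v_i]+b\langle\partial_iG(v),v_i\rangle-\langle g_i,v_i\rangle.\tag{3.3}$$

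*Proof of Theorem 1.5.* Combine the first identity in (3.3) with Lemma 3.1. For $\lambda=\gamma$ the $d_l$ are nonnegative by continuity. ∎

We need averaged versions of these identities. A bar denotes convolution in $t$ with a fixed smooth probability density supported in $(-1,1)$. Let
$$I_t:=(t-1,t+1)\times\mathbb S^{n-1},\qquad A(t):=\|v\|_{H^m(I_t)},\qquad\delta(t):=\|v_t\|_{H^{m-1}(I_t)}.$$
Integrating by parts against the density, or against its derivative, we can leave at most $m$ derivatives on each factor in $B_1,B_2,B_3$. Since $v_i\partial_iG\ge0$ and $v\cdot\nabla G=4G$, we obtain
$$\overline W=\tfrac12\overline{Q[v]}+\overline\Gamma+O(\delta^2),\qquad\overline H_i=\overline{H^0[v_i]}+O(A\delta),\qquad|\overline H_i'|\le CA\delta,\tag{3.4}$$
$$\overline H'=2\overline W+2\overline\Gamma+O(\delta^2)-\overline{\langle g,v\rangle},\qquad\overline H_i'\ge\overline{Q[v_i]}-C\delta^2-\overline{\langle g_i,v_i\rangle}.\tag{3.5}$$
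Moreover, by Lemma 2.1,
$$A^2+\overline\Gamma+|\overline W|+|\overline H|\le C\big(a_\lambda(x,e^{t+2})+e^{(2m-\lambda)t}\|f\|\big)^2.\tag{3.6}$$

**Proposition 3.2.** *Let $\lambda$ be admissible, let $u$ be a solution in $B_R(x)$, and let $0<s<R$. Put $\varepsilon:=a_\lambda(x,s)+a_\lambda(x,R)+R^{2m-\lambda}\|f\|$. Then*
$$\max_{s\le r\le R}a_\lambda(x,r)\le C\varepsilon,\qquad\int_{\log s-2}^{\log R-2}\|v_t\|_{L^2(\mathbb S^{n-1})}^2\,dt\le C\varepsilon^2 .$$

*Proof.* We may take $R=1$. Put $t_0:=\log s-2$, $t_1:=-2$ and $X:=\varepsilon+\max_{[s,1]}a_\lambda$. The quantities in (3.6) are at most $C\varepsilon^2$ at $t_0$ and $t_1$, and at most $CX^2$ in between. The function
$$Z(t):=\overline W(t_0)+\int_{t_0}^t(\overline{\mathcal D}+\sigma\overline\Gamma)\tag{3.7}$$
is nondecreasing, and $|\overline W-Z|\le C\|f\|Xe^{mt}$. Therefore
$$\int_{t_0}^{t_1}(\overline{\mathcal D}+\overline\Gamma)\le C\varepsilon X.\tag{3.8}$$
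By Lemma 3.1 and the bounds at the endpoints, $\sup\delta^2+\int\delta^2\le C\varepsilon X$ on $[t_0,t_1]$.

Now (3.5) shows that $\overline H'-2Z$ has $L^1$ norm at most $C\varepsilon X$. So $\overline H$ is within $C\varepsilon X$ of a convex function, and hence $\overline H\le C\varepsilon X$. Since $d_0\ge c$, (3.4) gives $\overline{\|v\|_{L^2}^2}\le CX\sqrt{\varepsilon X}$. Finally,
$$a_\lambda(x,r)^2=c\int_{-\infty}^{\log r}e^{(2\lambda+n)(t-\log r)}\|v(t)\|^2_{L^2}\,dt .$$
Thus $X^2\le C\varepsilon^2+CX\sqrt{\varepsilon X}$, so $X\le C\varepsilon$. Both claims follow. ∎

The exponent $\lambda=0$ gives a local maximum estimate. For scalar fourth order equations with strong absorption, compare [T].

**Proposition 3.3.** *Every solution in $B_{2r}(x)$ satisfies $\sup_{B_r(x)}|u|\le C\big(h(x,2r)+r^{2m}\|f\|\big)$.*

*Proof.* For $n<2m$, use Lemma 2.1 and Sobolev embedding. The case $n=2m$ reduces to $n=2m+1$ by adding a variable. So let $n>2m$, in which case $\lambda=0$ is admissible. It suffices to show that $|u(0)|\le C$ when $h(0,1)+\|f\|\le1$.

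As $t\to-\infty$, $v$ tends to the constant $u(0)$ in $H^m(I_t)$. Constants are polyharmonic, so $e_0(0)=0$. Hence $\overline W(-\infty)=0$ and $\overline H(-\infty)=c|u(0)|^2$ with $c>0$. By Young's inequality, $\overline W'\ge\frac12\overline{\mathcal D}+\sigma\overline\Gamma-Ce^{4mt}$. Consequently, for $t\le-2$,
$$\overline W\ge-Ce^{4mt},\qquad\int_{-\infty}^{-2}\delta^2\le C,\qquad\|v(t)\|_{L^2}\le C|t|.$$
Integrating (3.5) gives $\overline H(-\infty)\le\overline H(-2)+C\le C$. ∎

Propositions 3.2 and 3.3 pass to the limit, so they hold in $\mathcal S$ with $f=0$.

## 4. A Liouville theorem for segregated limits

Fix an admissible $\lambda$ and a constant $C_0$. Let $\mathcal S_\lambda$ be the set of $U\in\mathcal S$ such that
$$a_\lambda(x,r)\le C_0\,a_\lambda(x,s)\qquad\text{for all }x\in\mathbb R^n\text{ and }0<s\le r.\tag{4.1}$$
It has the same invariances as $\mathcal S$. By (2.1), its elements with $h(0,1)=1$ form a compact subset of $L^2_{\rm loc}$.

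**Proposition 4.1.** *If $U\in\mathcal S_\lambda$ is not identically zero, then one of its components is nonzero almost everywhere.*

*Proof.* We use Federer's dimension reduction [F].

*Step 1: $U\ne0$ a.e.* By the Calderón–Zygmund theorem [Z, Theorem 3.4.2], at almost every $x$ an $H^m$ function differs from its Taylor polynomial of degree $m$ by $o(s^m)$ in quadratic mean on $B_s(x)$. All derivatives of $U$ up to order $m$ vanish a.e. on $\{U=0\}$. So $h(x,s)=o(s^m)$ at almost every point of this set. Since $\lambda<m$, one such point together with (4.1) would give $U\equiv0$.

It remains to exclude that $U$ has two nontrivial components. Suppose that such maps exist in $\mathcal S_\lambda$. Choose one that is translation invariant along a subspace $Y$ of the largest possible dimension.

*Step 2: two components are present at all large scales.* There is $\varepsilon_0>0$ such that, for nonzero elements of $\mathcal S_\lambda$,
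$$\frac{\hat h}{h}(0,2r)\le\varepsilon_0\quad\Longrightarrow\quad\frac{\hat h}h(0,r)\le\frac12\,\frac{\hat h}h(0,2r).$$
Indeed, take $r=1$ and a sequence with $h(0,2)=1$ and $\hat h(0,2)\to0$. By Step 1, any limit has one component that is nonzero a.e. in $B_2$. Lemma 2.3 then gives $\hat h(0,1)\le o(1)\hat h(0,2)$, while $h(0,1)\ge c$ by (4.1).

We may assume $\hat h(0,1)>0$, so that $\hat h/h$ has a positive lower bound for radii in $[1,2]$. Iterating the implication, we conclude that
$$\hat h(0,R)\ge\varepsilon_0h(0,R)\quad\text{for all large }R.\tag{4.2}$$

*Step 3: a homogeneous example.* Let $\lambda_0:=\limsup_{R\to\infty}\log h(0,R)/\log R$. By (4.1) and Proposition 3.3, $0\le\lambda_0\le\lambda$.

We select Pólya peaks. Given $\varepsilon>0$, choose $T>1/\varepsilon$ at which $a_{\lambda_0-\varepsilon}(0,\cdot)$ attains its maximum over $[1,T]$. Then let $R$ maximize $a_{\lambda_0+\varepsilon}(0,\cdot)$ over $[T,\infty)$. For $\rho\ge1/R$ we have
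$$h(0,\rho R)\le h(0,R)\max\{\rho^{\lambda_0-\varepsilon},\rho^{\lambda_0+\varepsilon}\}.$$
As $\varepsilon\to0$, a subsequence of $U(R\,\cdot)/h(0,R)$ converges to some $V\in\mathcal S_\lambda$. This map satisfies (4.2) at every radius, and $a_{\lambda_0}(0,\rho)\le1=a_{\lambda_0}(0,1)$ for all $\rho$.

Suppose that $\lambda_0\le m-\frac n2$. Then $D^mV\in L^2(\mathbb R^n)$ by (2.1). Hence every limit of $\rho^{n/2-m}V(\rho\,\cdot)$ as $\rho\to\infty$ is a polynomial. A segregated polynomial has $\hat h=0$, so these limits vanish by (4.2). Then (2.1) gives $D^mV=0$, and for the same reason $V=0$. This is false, so $\lambda_0$ is admissible.

We may therefore apply Proposition 3.2 to $V$ with exponent $\lambda_0$. It gives $\int_{\mathbb R}\|v_t\|^2_{L^2}<\infty$, and radii $\rho_j$ tending to $0$ or to $\infty$ with $a_{\lambda_0}(0,\rho_j)\ge c$. A limit of $\rho_j^{-\lambda_0}V(\rho_j\,\cdot)$ is thus nonzero and homogeneous of degree $\lambda_0$. It is $Y$-invariant and, by (4.2), has two nontrivial components. We call it $V$ again, with $V_1,V_2\not\equiv0$.

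*Step 4: reduction to one variable.* Suppose that $\dim Y\le n-2$. Join a Lebesgue point of $V$ with $V_1\neq0$ to one with $V_2\ne0$ by a path in $\mathbb R^n\setminus Y$. For small $r$, continuity gives a point $x_r$ on the path where $h_1(x_r,r)^2=\frac12h(x_r,r)^2$.

Along a subsequence, $x_r\to x_0\notin Y$ and $V(x_r+r\,\cdot)/h(x_r,r)$ converges in $\mathcal S_\lambda$. The limit has two nontrivial components. By Euler's identity for $V$, it is invariant along $Y+\mathbb Rx_0$. This contradicts the choice of $Y$.

Hence $V$ depends on one variable $y$, and we may write $V_1=c\,y_+^{\lambda_0}$ with $c\ne0$. Since $V_1\in H^m_{\rm loc}$, we have $m-\frac12<\lambda_0<m$. Applying (2.2) in $\{y>0\}$ gives
$$(-1)^m\lambda_0(\lambda_0-1)\cdots(\lambda_0-2m+1)\le0 .$$
But none of the $2m$ factors $\lambda_0-j$ vanishes and exactly $m$ are negative, a contradiction. ∎

## 5. A dichotomy for the growth, and proof of Theorem 1.2

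At each point, either $u$ grows at most like $r^\lambda$, or below some radius the coupling term is under control. Alternatives of this general kind are used for Bernoulli problems in [DK, DKV, DHN].

A solution is *normalized* if it is defined in $B_4$ and $h(0,4)+\|f\|\le1$. Let $\lambda$ be admissible or critical. Write $a=a_\lambda$ and $\kappa(x,r):=\beta r^{2m}h(x,r)^2$. We isolate two properties of normalized solutions.

**(T)** For $x\in B_2$ and $0<s\le r\le1$, we have $a(x,r)\le C_0\big(1+a(x,s)\big)$.

**(P)** Let $u^k$ be normalized, $x_k\in B_{3/2}$ and $r_k\le1$, with $a(x_k,r_k)\to\infty$ and $\kappa(x_k,r_k)\to\infty$. Then a subsequence of
$$U^k:=u^k(x_k+r_k\,\cdot)/h(x_k,r_k)$$
converges in $L^2_{\rm loc}$ to a map one of whose components is nonzero a.e.

In (P) we necessarily have $r_k\to0$. If (T) holds, then by Lemma 2.1 a subsequence of $U^k$ converges to a nonzero $U\in\mathcal S$ satisfying (4.1). So for admissible $\lambda$ both properties hold, by Propositions 3.2 and 4.1.

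**Proposition 5.1.** *Assume (T) and (P). There are constants $M$ and $C$ such that the following hold for every normalized solution.*

**1°** *If $x\in B_{3/2}$, $\rho\le1$ and $a(x,\rho)\ge M$, then*
$$\beta|\nabla G(u(x))|\le C\|f\|+C\rho^{-2m}h(x,\rho)\min\{1,\rho^{-1}\beta^{-1/\sigma}\}.$$

**2°** *If $x\in B_1$ and $r\le\frac12$, then $\int_{B_r(x)}|D^mu|^2\le Cr^{n+2\lambda-2m}$.*

*Proof.* By (P) and Lemma 2.3, arguing by contradiction, there is $K\ge1$ such that
$$\hat h(x,s)\le2^{-2m-1}\big(\hat h(x,2s)+s^{2m}\|f\|\big)\quad\text{whenever }a(x,s)\ge K\text{ and }\kappa(x,s)\ge K.\tag{5.1}$$
Take $M$ so large that $a(x,\rho)\ge M$ forces $\rho\le\frac18$ and, by (T), $a(x,s)\ge K$ for all $s\le\rho$. For these $s$, (T) and Proposition 3.3 give
$$h(x,2s)+\sup_{B_s(x)}|u|\le Ch(x,s).$$

Let $\ell$ be the largest $s\in(0,\rho]$ with $\kappa(x,s)\le K$. Since $a(x,\ell)\ge1$, we have $\ell\le C\beta^{-1/\sigma}$. If $\ell<\rho$, then (5.1) holds for $s\in[\ell,\rho]$, and iteration yields
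$$\hat h(x,\ell)\le C(\ell/\rho)^{2m+1}h(x,\rho)+C\ell^{2m}\|f\|.$$
If $\ell=\rho$, this is trivial.

In $B_\ell(x)$ we have $\beta|u|^2\le C\ell^{-2m}$. So each equation is linear with a potential that is bounded at scale $\ell$, and interior estimates give $|u_j(x)|\le C\big(h_j(x,\ell)+\ell^{2m}\|f\|\big)$. Since $|\nabla G(u)|\le C|u|^2\min_i\sum_{j\ne i}|u_j|$, we obtain
$$\beta|\nabla G(u(x))|\le C\ell^{-2m}\hat h(x,\ell)+C\|f\|\le C\,\frac\ell\rho\,\rho^{-2m}h(x,\rho)+C\|f\|.$$
This proves **1°**.

For **2°**, fix a large constant $M'$. Let $\rho$ be the largest radius in $(0,1]$ with $a(x,\rho)=M'$, or $\rho=0$ if there is none. Then $\rho$ is small and $a(x,r)\le M'$ for $\rho\le r\le1$. Lemma 2.1 gives **2°** for $r\ge\rho/2$.

If $y\in B_\rho(x)$, then $a(y,2\rho)\ge cM'\ge M$ and $h(y,2\rho)\le Ch(x,3\rho)\le C\rho^\lambda$. By **1°**, $|\Delta^mu|\le C\rho^{\lambda-2m}$ in $B_\rho(x)$. Hence $|D^mu|\le C\rho^{\lambda-m}$ in $B_{\rho/2}(x)$, which gives **2°** for $r<\rho/2$. ∎

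*Proof of Theorem 1.2.* We may increase $\lambda$ so that it is admissible and noninteger. Statement **2°**, Poincaré's inequality and Campanato's characterization of Hölder spaces give the $C^\lambda$ bound for normalized solutions. The theorem follows by scaling and covering. ∎

For $\lambda=m$, statement **2°** says that $D^mu$ is bounded. So Theorem 1.1 follows once (T) and (P) are proved in the critical case.

## 6. The three-ball inequality in the critical case

In this section and the next, $n=2$ and $a=a_m$. We write $Ju:=\sum_{j\le m-1}|D^ju|$, and we use the same notation on the cylinder.

**Lemma 6.1.** *Let $u$ be normalized, $\beta\ge1$ and $x\in B_1$. Then*
$$\beta|\nabla G(u(x))|\le C\|f\|+C\,Ju(x)^{-4m-2}\beta^{-\frac1{4m}},\qquad\min\{Ju_i(x),Ju_j(x)\}\le C\beta^{-\frac1{8m}}\quad(i\ne j).$$

*Proof.* By Theorem 1.2, in $B_\rho(x)$ the map $u$ differs from its Taylor polynomial of degree $m-1$ by at most $C\rho^{m-1/2}$. So $a_{m-1/2}(x,\rho)\ge M$ for $\rho=c\,Ju(x)^2$ with $c$ small. The first bound follows from Proposition 5.1 with $\lambda=m-\frac12$.

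Let $\theta$ be the minimum in the second claim, and take $\rho=c\theta^2$. In $B_\rho(x)$, both $u_i$ and $u_j$ are small relative perturbations of polynomials of size at least $c'\theta\rho^{m-1}$. For polynomials of bounded degree, the norm of a product is comparable to the product of the norms. Thus $\int_{B_\rho(x)}u_i^2u_j^2\ge c''\theta^{8m}$, and Lemma 2.1 concludes the proof. ∎

In particular, every $U\in\mathcal S$ lies in $C^{m-1,\alpha}_{\rm loc}$ for all $\alpha<1$ and is polyharmonic in $\{JU\ne0\}$.

We now pass to the cylinder. Consider a range of scales on which $a(x,r)$ and $r^m\|f\|$ are bounded. By Theorem 1.2 and (3.6), $v$ is bounded there in $C^{m-1,1/2}(I_t)\cap H^m(I_t)$. Put
$$\tau(t):=b(t)^{-\frac1{4m(4m+3)}}+\|f\|e^{mt}.$$
Where $b\ge1$, Lemma 6.1 gives the pointwise statements
$$Jv\ge\tau\ \Longrightarrow\ |\mathcal Pv|\le C\tau,\qquad\qquad\min\{Jv_i,Jv_j\}\le C\tau\quad(i\ne j).\tag{6.1}$$

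Split $v=p+w$, where $p$ is the projection on the frequencies $e^{iq\theta}$ with $q\in\{2-m,4-m,\dots,m-2\}$. By Lemma 3.1, on any interval $I$,
$$\int_I\mathcal D\ge c\|w_t\|^2_{H^{m-1}(I\times\mathbb S^1)}+c\|p''\|^2_{H^{m-2}(I)},\qquad H^0[v]\ge c\|w\|^2_{L^2}.\tag{6.2}$$
Thus $\mathcal D$ does not control $p'$. The uncontrolled modes correspond to the polyharmonic functions $r^me^{iq\theta}\log r$.

To recover control we use that $p(t,\cdot)$ solves a constant coefficient ODE of order $m-1$ in $\theta$. Hence, for every $\theta$,
$$|p(t)|\le C\sum_{j\le m-2}|\partial_\theta^jp(t,\theta)|,\qquad\text{and likewise for }p'.\tag{6.3}$$

**Proposition 6.2.** *Property (T) holds in the critical case.*

*Proof.* Suppose not. Dividing by $\max_{[s,1]}a(x,\cdot)$, we get a sequence of solutions, whose index we omit, such that
$$\max_{[s,1]}a=1,\qquad a(s)+a(1)+\|f\|\to0 .$$
In particular $s\to0$. We will show that $v\to0$ uniformly on this range, which contradicts $\max a=1$.

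*Step 1: slow variation.* Let $j$ run over the integers from $j_0:=\lfloor\log s\rfloor-10$ to $j_1:=-10$. Put
$$K_j:=[j-3,j+3]\times\mathbb S^1,\quad D_j:=\int_{j-3}^{j+3}(\mathcal D+\Gamma),\quad\delta_j:=\|v_t\|_{H^{m-1}(K_j)},\quad\tau_j:=\tau(j).$$
Define $Z$ by (3.7) with $t_0=j_0-4$. The argument leading to (3.8) gives
$$|\overline W-Z|\le C\tau,\qquad D_j\le C\big(Z(j+4)-Z(j-4)\big),\qquad\sum_jD_j\to0 .$$
Also $|Z(t)-Z(j)|\le CD_j$ for $|t-j|\le1$. By (6.2),
$$\delta_j\le C\sqrt{D_j}+C\min_{|t-j|\le3}|p'(t)|.\tag{6.4}$$
The function $p$ is bounded, $\int|p''|^2\to0$, and the length of the range tends to infinity. Hence $p'\to0$ uniformly, and so $\sup_j\delta_j\to0$.

*Step 2: we may assume that $b(j_0)\to\infty$.* Let $\ell:=\beta^{-1/(4m)}$ and suppose that $s\le C\ell$ along a subsequence. Put $\ell':=\max\{s,\min\{\ell,e^{-10}\}\}$. At scale $\ell'$ the coupling is bounded, so the rescaled solutions are bounded in $C^{m+1}(B_{1/2})$. Taylor's formula gives
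$$a(r)\le C\big(a(s)+r/\ell'\big)\qquad\text{for }s\le r\le\ell'.$$
By Step 1, $\|v(t)\|_{L^2}$ changes by $o(1)$ on intervals of bounded length. It follows that $a\to0$ uniformly on $[s,\min\{L\ell',1\}]$ for each fixed $L$. Hence $\ell'\to0$, and we can replace $s$ by $L\ell'$ with $L\to\infty$ slowly.

From now on we thus have $\sum_j\tau_j^{1/2}\to0$.

*Step 3: flat and free indices.* Call $j$ *flat* if $Jv\le\tau$ at some point of $K_j$, and *free* otherwise.

Let $j$ be flat. The function $w_t$ is bounded in $C^{m-2,1/2}(K_j)$. By (6.2) and Sobolev embedding, it is $O(\sqrt{D_j})$ in $W^{m-2,16}(K_j)$. Interpolation gives $\|w_t\|_{C^{m-2}(K_j)}\le CD_j^{2/5}$. Applying (6.3) at the point where $Jv\le\tau$, and using (6.4), we find
$$\delta_j\le C\big(D_j^{2/5}+\tau_j\big),\qquad|p(j)|\le C\big(\|w\|_{C^{m-2}(K_j)}+\delta_j+\tau_j\big).\tag{6.5}$$

Let $j$ be free. Then $|\mathcal Pv|\le C\tau_j$ in $K_j$, and hence $4\Gamma=\langle g-\mathcal Pv,v\rangle\le C\tau_j$ there. Write $w=y+w_*$, where $y$ contains the frequencies $\pm m$. By (3.2), $e_0$ vanishes on $p$ and $y$, while $|e_0(q)|\ge c(1+q)^{2m}$ on the frequencies of $w_*$.

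Averaging the equation in $t$ and dividing by $e_0$ gives $\|\overline w_*(j)\|_{L^2}\le C(\delta_j+\tau_j)$. By Poincaré's inequality in $t$ and interior elliptic estimates, the same bound holds for $\|w_*\|_{H^m(I_j)}$. Therefore (3.4) yields
$$|Z(j)|\le C(\delta_j^2+\tau_j),\qquad\overline H(j)=H^0[\overline y(j)]+O(\delta_j+\tau_j).\tag{6.6}$$

Furthermore $P_m(1+z)=zR(z)$ with $R(0)\ne0$. The function $R(\partial_t)\overline y=R(0)\overline y+O(\delta)$ therefore has derivative $O(\tau)$ near free indices. If all indices in $[j',j'']$ are free, we conclude that
$$|\overline H(j'')-\overline H(j')|\le C\Big(\delta_{j'}+\delta_{j''}+\sum_{j=j'}^{j''}\tau_j\Big).\tag{6.7}$$

*Step 4: exceptional indices.* Fix a large constant $C_1$. Call $j$ *exceptional* if $\delta_j^2\le\tau_j$, or if
$$\delta_j\le C_1D_j^{2/5}\quad\text{and}\quad|Z(j)|\le C_1\delta_j^2.\tag{6.8}$$
We claim that
$$\sum_{j\text{ exceptional}}\delta_j\to0.\tag{6.9}$$
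Indices of the first kind are handled by Step 2. Consider those satisfying (6.8) with $2^{-i-1}<D_j\le2^{-i}$. They lie in an interval on which the monotone function $Z$ varies by at most $C2^{-4i/5}$. Apart from those within distance $4$ of its ends, their $D_j$ therefore sum to at most $C2^{-4i/5}$.

So there are at most $C2^{i/5}$ of them, and they contribute at most $C2^{-i/5}$ to (6.9). Since $\sup_jD_j\to0$, only large $i$ occur, and (6.9) follows.

*Step 5: $w$ tends to zero.* By (6.5) and (6.6), each nonexceptional index has one of three types:

- type $+$: $Z(j)>C_1\delta_j^2$;
- type $-$: $Z(j)<-C_1\delta_j^2$;
- type $0$: $j$ is free and $\delta_j>C_1D_j^{2/5}$.

Since $Z$ is nondecreasing, all indices of type $-$ precede all indices of type $+$. We estimate the increments $\overline H(j+1)-\overline H(j)$.

Each increment is $O(\delta_j)$ by (3.4). So the exceptional indices contribute $o(1)$ in total.

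For nonexceptional $j$, (3.5) shows that the increment is $2Z(j)+O(\delta_j^2+D_j)$. It is thus at least $-CD_j$ for type $+$, and at most $CD_j$ for type $-$.

Let $j$ have type $0$. Then $D_j=o(\delta_j^2)$, so (6.4) gives $\delta_j\le C\delta_{j\pm1}$. By (6.6), $|Z(j\pm1)|\le C\delta_{j\pm1}^2$, with $C$ independent of $C_1$. Hence a neighbour of $j$ is exceptional or of type $0$. Each end of a maximal run of type $0$ is therefore an end of the range, or is adjacent to an exceptional index whose $\delta$ controls its own. By (6.7) and (6.9), the changes of $\overline H$ across all these runs have absolute sum $o(1)$. The change across a part of one run is also $o(1)$.

Now fix $j$. If no index of type $+$ precedes $j$, we sum the increments from $j_0$ to $j$. Otherwise no index of type $-$ lies in $[j,j_1]$, and we sum from $j$ to $j_1$. In both cases,
$$\overline H(j)\le\max\{\overline H(j_0),\overline H(j_1)\}+o(1)=o(1).$$
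By (3.4), (6.2) and the Hölder bound on $v$, it follows that $\sup_j\|w\|_{C^{m-1}(K_j)}\to0$.

*Step 6: $p$ tends to zero.* This holds at $j_0$ and $j_1$, and at flat indices by (6.5). For each frequency $q$ of $p$, (3.2) gives $P_{|q|}(1+z)=z^2R_q(z)$ with $R_q(0)\ne0$. Let $p_q$ be the corresponding Fourier coefficient and put $\tilde p:=R_q(\partial_t)\overline p_q/R_q(0)$, so that $\tilde p=p_q+o(1)$.

On a run of free indices we have $|\tilde p''|\le C\tau$. Since $\tau''\ge c\tau$, the function $|\tilde p|+C'\tau$ is convex there. It is $o(1)$ at both ends of a maximal run, and hence throughout the run. So $p\to0$ uniformly, which completes the proof. ∎

## 7. A product estimate for two components, and proof of Theorem 1.1

In the critical case, the profile $((x_2)_+^m,(x_2)_-^m)$ has the allowed growth, so Section 4 has no analogue. We show instead that two components which coexist at one scale persist at all larger scales. This plays the role of the formula of [ACF]. As in that paper, the planar inequality behind it is Wirtinger's.

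For a real function $\phi$ on $\mathbb S^1$, define a $\mathbb C^m$-valued function and a number by
$$\mathcal A\phi:=\frac{2^{m-1}}{\sqrt m}\Big(\partial_z^j\partial_{\bar z}^{m-1-j}(r^m\phi)\big|_{r=1}\Big)_{j=0}^{m-1},\qquad L[\phi]:=\Big(\int_{\mathbb S^1}|\mathcal A\phi|\Big)^2 .$$
We claim that
$$Q[\phi]=\int_{\mathbb S^1}\big(|(\mathcal A\phi)'|^2-|\mathcal A\phi|^2\big),\qquad\|\mathcal A\phi\|_{L^2}\simeq\|\phi\|_{H^{m-1}}.\tag{7.1}$$
Take $\phi=e^{iq\theta}$ and put $y_l:=q+m-2l$ for $0\le l\le m$. The $j$th entry of $\sqrt m\,\mathcal A\phi$ is $\pm\big(\prod_{l\ne j,j+1}y_l\big)e^{i(y_j-1)\theta}$. At most one $y_l$ vanishes, which gives the second claim. For the first, note that $(y_j-1)^2-1=y_jy_{j+1}$. By telescoping and (3.2), we have the polynomial identity
$$\sum_{j=0}^{m-1}\frac{\prod_ly_l^2}{y_jy_{j+1}}=\frac{m\prod_ly_l^2}{y_0y_m}=m\,e_0(|q|).$$

**Lemma 7.1.** *There is $c_0=c_0(m)>0$ with the following property. Let $\phi_1,\phi_2\in H^m(\mathbb S^1)$ satisfy $\|\phi_i\|_{C^{m-1}}\le\Lambda$, $L[\phi_i]\ge\Lambda^{-2}$, and $\min_i|\mathcal A\phi_i|\le\tau\le1$ pointwise. Then, with constants depending on $\Lambda$,*
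$$\varepsilon^2:=\frac{Q[\phi_1]}{L[\phi_1]}+\frac{Q[\phi_2]}{L[\phi_2]}+C\tau\ge0,\qquad\big|H^0[\phi_i]-c_0L[\phi_i]\big|\le C'\varepsilon,\qquad|Q[\phi_i]|\le C'(\varepsilon+\varepsilon^2).$$

*Proof.* Let $V_i:=\mathcal A\phi_i/\sqrt{L[\phi_i]}$, $\rho_i:=(|V_i|-\Lambda\tau)_+$ and $\psi:=\rho_1-\rho_2$. Then $\rho_1\rho_2=0$ and $\int\psi=O(\tau)$. By (7.1),
$$\sum_i\frac{Q[\phi_i]}{L[\phi_i]}=\int(\psi'^2-\psi^2)+\sum_i\int(|V_i'|^2-\rho_i'^2)+O(\tau).$$
Let $\psi_1$ be the part of $\psi$ with frequencies $\pm1$. For a suitable $C$,
$$\varepsilon^2\ge\tau+c\|\psi-\psi_1\|^2_{H^1}+\sum_i\int(|V_i'|^2-\rho_i'^2),\tag{7.2}$$
and the last integrands are nonnegative.

It suffices to prove the second claim and the bound $Q[\phi_i]\ge-C\varepsilon$, since the upper bound on $Q[\phi_i]$ then follows from the definition of $\varepsilon$. Both are trivial unless $\varepsilon$ is small.

Since $\int|\psi|=2+O(\tau)$, (7.2) gives, after a rotation,
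$$\big\||V_1|-\tfrac12(\sin\theta)_+\big\|_{L^\infty}\le C\varepsilon.$$
So $(|V_1|-C\varepsilon)_+$ is supported in a half circle. Wirtinger's inequality there gives $Q[\phi_1]\ge-C\varepsilon$.

On the arc $\{\sin\theta\ge C''\varepsilon\}$ we have $|V_1|\ge\frac14\sin\theta$. By (7.2), the direction $e:=V_1/|V_1|$ satisfies $\int|V_1|^2|e'|^2\le\varepsilon^2$ on this arc. Hence $|e(\theta)-e(\frac\pi2)|\le C\varepsilon(\sin\theta)^{-1/2}$ there. It follows that $V_1$ is uniformly within $C\varepsilon$ of the finite dimensional space $\mathcal E:=\{\xi(\sin\theta)_+:\xi\in\mathbb C^m\}$.

By (7.1), the range of $\mathcal A:H^{m-1}\to L^2$ is closed. So $V_1$ is within $C\varepsilon$, in $L^2$, of the intersection of this range with $\mathcal E$. If $\mathcal A\phi\in\mathcal E$, then $D^{m-1}(r^m\phi)$ is a constant tensor times $(x_2)_+$. By homogeneity, $r^m\phi$ is then independent of $x_1$ and vanishes for $x_2<0$.

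Thus $\phi_1$ is within $C\varepsilon$, in $H^{m-1}$, of a multiple of $\phi_*:=(\sin\theta)_+^m$. The functionals $H^0$ and $L$ are rotation invariant and locally Lipschitz on $H^{m-1}$. The claim for $\phi_1$ follows with $c_0:=H^0[\phi_*]/L[\phi_*]$, which is positive by (6.2). The argument for $\phi_2$ is the same. ∎

**Proposition 7.2.** *Property (P) holds in the critical case.*

*Proof.* By Proposition 6.2 and Theorem 1.2, a subsequence of $U^k$ converges in $C^{m-1}_{\rm loc}$ to a nonzero $U\in\mathcal S$. Let $F:=\{JU=0\}$. On each connected component of $\mathbb R^2\setminus F$, the map $U$ is real analytic. So exactly one $U_i$ is nontrivial there, and it is nonzero a.e. This proves (P) if $F$ has at most one point. Assume that $F$ has at least two.

*Step 1: $U$ is homogeneous about each point of $F$.* Take $x\in F$ as the center, and put $R_k:=1/(2r_k)$ and $t_1:=\log R_k-10$. Denote by $\beta_k$ and $f^k$ the data of $U^k$. By (T), the maps $U^k$ satisfy
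$$a(x,R)\le C\quad(1\le R\le R_k),\qquad a(x,R_k)+R_k^m\|f^k\|\to0.\tag{7.3}$$

Write $\overline W^k_\lambda$ for the averaged energy of $U^k$ with exponent $\lambda$. For admissible $\lambda$, the limit $U$ has $a_\lambda(x,\rho)\to0$ as $\rho\to0$, because $JU(x)=0$ and $U\in C^{m-1,\alpha}_{\rm loc}$ for all $\alpha<1$. So (3.3) and (3.6) give $\liminf_k\overline W^k_\lambda(t)\ge0$ for each fixed $t$.

By the $H^m$ bounds, $\overline W_\lambda^k(t)$ is continuous in $\lambda$, uniformly in $k$. The same lower bound therefore holds for $\lambda=m$. On the other hand, $\overline W_m^k(t_1+5)\to0$ by (7.3). Hence, with exponent $m$,
$$\int_t^{t_1+4}\mathcal D\to0\qquad\text{for each fixed }t.\tag{7.4}$$
By (6.2), the limit has $w_t=0$ and $p''=0$. Since $p$ is bounded as $t\to+\infty$, it is constant. So $U$ is homogeneous of degree $m$ about $x$.

Homogeneity about two points implies invariance along the line through them. After a rigid motion, $0\in F$ and
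$$U=\xi^+(x_2)_+^m+\xi^-(x_2)_-^m,$$
where $\xi^\pm$ lie on coordinate axes of $\mathbb R^N$.

*Step 2: $|\xi^+|=|\xi^-|$.* This map satisfies $\int D^mU\cdot D^m(\eta U)=0$ for every test function $\eta$. Testing (1.1) with $\eta U^k$ then shows that $U^k\to U$ in $H^m_{\rm loc}$ and $\beta_kG(U^k)\to0$ in $L^1_{\rm loc}$. Testing with $\eta\,\partial_2U^k$ gives
$$\int\Big[D^mU^k\cdot\big(D^m(\eta\,\partial_2U^k)-\eta D^m\partial_2U^k\big)-\Big(\tfrac12|D^mU^k|^2+\beta_kG(U^k)\Big)\partial_2\eta\Big]\to0 .$$
After expanding, only derivatives of $U^k$ of order at most $m$ occur, so we can pass to the limit. Computing on the two half-planes, we find
$$\tfrac12(m!)^2\big(|\xi^-|^2-|\xi^+|^2\big)\int\eta(x_1,0)\,dx_1=0.$$
So both $\xi^\pm$ are nonzero. If they lie on the same axis, (P) holds. It remains to exclude that they lie on different axes, say the first and the second.

*Step 3: the two components persist.* Use the center $0$, and put $L_i(t):=L[v_i(t,\cdot)]$ for $i=1,2$. By (7.3) and (7.4), arguing as in Step 1 of Proposition 6.2, we have $\sup_{[0,t_1]}\delta\to0$. Also $\int_{-1}^{t_1+1}\tau\to0$. By (7.1),
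$$|\overline L_i'(t)|+\sup_{|s-t|\le1}|L_i(s)-\overline L_i(t)|\le C\delta(t).\tag{7.5}$$

There are constants $c_*,C_*>0$ such that $\overline L_1\overline L_2(0)\to c_*$ and $\overline L_i\le C_*$ on $[0,t_1]$. Moreover $\overline L_i(t_1)\to0$. Let $T\in(0,t_1)$ be the first time at which $\min_i\overline L_i=c_*/(2C_*)$. Then
$$\overline L_1\overline L_2(T)\le c_*/2.\tag{7.6}$$

By (7.5), $L_1$ and $L_2$ have a positive lower bound on $[-1,T+1]$. For $t$ in this interval, the open sets $\{\theta:Jv_i(t,\theta)>C\tau\}$, $1\le i\le N$, are disjoint by (6.1), and two of them are nonempty. They cannot cover the circle, so $Jv\le C\tau$ at some point of it. By (6.3), Lemma 3.1 and Sobolev embedding on the circle, $|p'|\le C(\sqrt{\mathcal D}+\tau)$ for almost every such $t$. With (7.4), this gives
$$\int_0^T(\delta^2+\tau)\to0.\tag{7.7}$$

Apply Lemma 7.1 to $v_1(t,\cdot)$ and $v_2(t,\cdot)$, with $C\tau(t)$ in place of $\tau$. Call the resulting quantity $\varepsilon(t)$, and let $E:=\big(\overline{\varepsilon^2}\big)^{1/2}$. By (3.5) and (7.5), on $[0,T]$,
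$$\sum_{i=1}^2\frac{\overline H_i'}{\overline L_i}\ge E^2-C\delta(E+E^2)-C(\delta^2+\tau)\ge\tfrac12E^2-C(\delta^2+\tau).\tag{7.8}$$
The left side is $O(\delta)$ by (3.4), so $E\to0$ uniformly. By (3.4) and Lemma 7.1, the functions $S_i:=\overline H_i-c_0\overline L_i$ satisfy $|S_i|\le C(E+\delta)\to0$.

Now define
$$\Phi:=c_0\log(\overline L_1\overline L_2)+\frac{S_1}{\overline L_1}+\frac{S_2}{\overline L_2}.$$
By (7.5) and (7.8),
$$\Phi'=\sum_{i=1}^2\Big(\frac{\overline H_i'}{\overline L_i}-\frac{S_i\overline L_i'}{\overline L_i^2}\Big)\ge\tfrac12E^2-C\delta E-C(\delta^2+\tau)\ge-C(\delta^2+\tau).$$
Using (7.7), we conclude that $\overline L_1\overline L_2(T)\ge c_*-o(1)$. This contradicts (7.6). ∎

*Proof of Theorem 1.1.* By Propositions 6.2 and 7.2, Proposition 5.1 applies with $\lambda=m$. It gives $|D^mu|\le C$ in $B_1$ for normalized solutions. The theorem follows by scaling and covering. ∎

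## 8. Proofs of Corollaries 1.3 and 1.4

*Proof of Corollary 1.3.* In the first case, choose a positive noninteger $\lambda'\in(\lambda,\gamma)$. By Theorem 1.2,
$$[u]_{C^{\lambda'}(B_{R/2})}\le CR^{-\lambda'}\sup_{B_R}|u|\to0\qquad\text{as }R\to\infty.$$
In the second case, Theorem 1.1 gives $D^mu=0$ in the same way. So $u$ is a polynomial of degree less than $m$. The equation then gives $4G(u)=u\cdot\nabla G(u)=0$, and at most one component is nonzero. ∎

*Proof of Corollary 1.4.* Convergence and regularity follow from Theorems 1.1 and 1.2. Lemma 2.1 gives $U_iU_j=0$.

Let $K\subset\{U_i\ne0\}$ be compact and let $j\ne i$. Near $K$ we have $|u_i^k|\ge c$ and $u_j^k\to0$ uniformly. Cover $K$ by balls of small radius $r$ with bounded overlap. Lemma 2.1 gives $\limsup_k\beta_k\int_K(u_j^k)^2\le Cr^{2m}$. Since $r$ is arbitrary, the coupling term in the $i$th equation tends to zero in $L^1(K)$. ∎

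## Appendix A. A one-dimensional example

**Proposition A.1.** *Let $N=2$ and $f=0$. There are uniformly bounded solutions $u^\beta$ of (1.1) in $(-1,1)\times\mathbb R$ such that $D^mu^\beta$ is not locally equicontinuous as $\beta\to\infty$.*

*Proof.* Let $u^\beta=u^\beta(x_1)$ minimize $\int_{-1}^1\big(\frac12|u^{(m)}|^2+\beta G(u)\big)$ under the conditions
$$u(1)=(1,0),\qquad u(-1)=(0,1),\qquad u^{(j)}(\pm1)=0\quad(1\le j\le m-1).$$
A competitor whose components have disjoint supports bounds the energy uniformly. So a subsequence converges in $C^{m-1}([-1,1])$ to a map $U$ with $U_1U_2=0$.

By Lemma 6.1, $U$ is a polynomial of degree at most $2m-1$ on each component of $\{JU\ne0\}$. The set $F:=\{JU=0\}\subset(-1,1)$ is nonempty, because neither $U_1$ nor $U_2$ vanishes identically. A polynomial of degree at most $2m-1$ with two zeros of order $m$ is zero, so $F$ is an interval $[x_-,x_+]$, possibly a point. On $(-1,x_-)$ the polynomial $U_2$ is nontrivial. Hence $U_1=0$ on $[-1,x_+]$.

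Suppose that $U_1$ is of class $C^m$ near $x_+$. On $[x_+,1]$, the polynomial $U_1'$ then has a zero of order at least $m$ at $x_+$ and one of order at least $m-1$ at $1$. Its degree is at most $2m-2$, so it vanishes. This contradicts $U_1(1)=1$. Thus $U\notin C^m$, and the claim follows. ∎
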